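\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}

\begin{document}
\title{P\'{o}lya's conjecture for convex domains of large dimension and Weyl's law without the logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove P\'{o}lya's conjecture for the Dirichlet Laplacian in every bounded convex domain of sufficiently large dimension. We also remove, in all dimensions, the logarithm from Courant's estimate of the remainder in Weyl's law: for any bounded open set, the remainder is at most $C_d\lambda^{d/2}$ times the volume of the $\lambda^{-1/2}$-neighborhood of the boundary. For Lipschitz domains, the second term of Weyl's formula is obtained up to a relative error which vanishes as $d\to\infty$, with no condition on periodic trajectories. These results follow from a two-sided estimate of the number of non-positive eigenvalues of a Schr\"{o}dinger operator through its heat kernel. The estimate is proved by partial annihilation of the Schr\"{o}dinger dynamics near the boundary.
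\end{abstract}

\section{Introduction}

Let $N_\Omega(\lambda)=\#\{\lambda_j\leq\lambda\}$ be the counting function of the Dirichlet Laplacian in a bounded open set $\Omega\subset R^d$. According to Weyl's law,
$$
N_\Omega(\lambda)\sim L_d|\Omega|\lambda^{d/2},\quad\lambda\to\infty,\qquad L_d=\frac{1}{(4\pi)^{d/2}\Gamma(d/2+1)}.
$$
Two old problems are attached to this formula. The first is P\'{o}lya's conjecture
\begin{equation}\label{polya}
N_\Omega(\lambda)\leq L_d|\Omega|\lambda^{d/2}\quad\text{for all}~\lambda>0.
\end{equation}
P\'{o}lya \cite{P} proved it for domains which tile the space. Later it was established for certain product domains \cite{La} and for balls \cite{FLPS}. The inequalities of Berezin \cite{Be} and Li-Yau \cite{LY} give (\ref{polya}) for any $\Omega$, but with the extra factor $(1+2/d)^{d/2}$, which tends to $e$ as $d\to\infty$. For convex domains, Frank and Larson \cite{FL2} obtained the sharp bound for Riesz means of some orders below one. The conjecture itself corresponds to the order zero.

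The second problem is the size of the remainder. Courant \cite{C} bounded it by $O(\lambda^{(d-1)/2}\ln\lambda)$ in 1920. The logarithm was removed for smooth boundaries by Seeley \cite{Se} and Pham The Lai \cite{Ph}, and for some classes of less regular boundaries by Ivrii \cite{I2}. The methods which apply to rough sets \cite{Lap}, \cite{NS} leave the logarithm in place even for Lipschitz domains. The second term of the asymptotics is known for smooth domains with few periodic billiard trajectories \cite{I1}. For Lipschitz domains it is known for the heat trace \cite{Br} and for Riesz means of positive order \cite{FL1}.

We will treat both problems by studying the number $N_0$ of non-positive eigenvalues of the Schr\"{o}dinger operator
\begin{equation}\label{H}
H=-\Delta-\mu+U(x)\quad\text{in}~L^2(R^d).
\end{equation}
Here $\mu>0$ is a constant, and the potential $U$ replaces the boundary condition. A weight $w$ marks the region where $U$ acts. We assume that both functions are Lipschitz and that, for some $\kappa\geq1$,

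(a) $U\geq0$, $|\nabla U|\leq\kappa$, and $\liminf_{|x|\to\infty}U(x)/|x|>0$;

(b) $0<w\leq1$, $|\nabla w|\leq w$, and $w(x)=1$ whenever $U(x)>0$.

Estimates of Cwikel-Lieb-Rozenblum (CLR) type bound $N_0$ from above through the heat kernel, with a loss of a constant factor. They fail when the underlying Markov process is recurrent, and Molchanov and Vainberg \cite{MV} overcame this by partial annihilation of the process. In order to find $N_0$ with the right constant and a small remainder, one has to overcome another kind of recurrence: the trajectories of the Schr\"{o}dinger dynamics return after reflections. We will annihilate them in the region marked by $w$.

Let $b_t$, $0\leq t\leq1$, be the Brownian bridge in $R^d$ whose coordinates have variance $2t(1-t)$. For a potential $V$, put
\begin{equation}\label{Z}
\pi_V(x)=Ee^{-\int_0^1V(x+b_t)dt},\qquad Z(V)=\int\pi_V(x)dx=(4\pi)^{d/2}\Tr e^{\Delta-V}.
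\end{equation}
Our general result is the following.

\begin{theorem}\label{tgen}
Let conditions (a), (b) hold, and let $P=Z(U/4-2w)-Z(U)$. There exist $\mu_0$ and $C$, depending only on $\kappa$, such that
\begin{equation}\label{gen}
\left|\frac{N_0}{L_d\mu^{d/2}}-Z(U)\right|\leq Cd^{-1/14}P\qquad\text{if}~~\mu=d/2\geq\mu_0.
\end{equation}
For any $d\geq1$ and $\mu\geq\max(\mu_0,d/2)$, the left-hand side does not exceed $C(\kappa,d,\mu)P$.
\end{theorem}

\textbf{Remark 1.} If $U=0$ in a large domain and $w$ decays away from its boundary, then $Z(U)$ is of the order of the volume, while $P$ is of the order of the surface area.

\textbf{Remark 2.} The role of the dimension can be explained as follows. A particle with energy $\mu=d/2$ has momentum of order $\sqrt d$, but the component normal to the boundary is typically of order one. Thus a reflection turns it by an angle of order $d^{-1/2}$, and many reflections are needed for a return. Weak annihilation is then enough to prevent returns.

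The main consequence of Theorem \ref{tgen} is the validity of (\ref{polya}), with a correction term, for convex domains of large dimension.

\begin{theorem}\label{tpolya}
There exists $d_0$ such that, for every $d\geq d_0$, every bounded convex domain $\Omega\subset R^d$ and every $\lambda>0$,
$$
N_\Omega(\lambda)\leq L_d\lambda^{d/2}\left(|\Omega|-\min\Big\{\frac{|\Omega|}{2},~\frac{|\partial\Omega|}{10}\sqrt{\frac{d}{2\lambda}}\Big\}\right).
$$
\end{theorem}

We do not compute $d_0$. The theorem does not settle (\ref{polya}) in low dimensions or for general non-convex domains.

The proof of Theorem \ref{tgen} occupies sections 2--5. Section 2 collects estimates of commutators. The annihilation is introduced in section 3, where the resolvent of the new operator is estimated up to the real axis. In section 4 we deduce that $N_0$ is close to a smoothed counting function, and in section 5 the latter is compared with $Z(U)$. Theorem \ref{tpolya} is proved in section 6.

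Section 7 deals with the remainder in Weyl's law. Its first result holds in all dimensions and needs no regularity.

\begin{theorem}\label{tweyl}
For every $d\geq1$, every bounded open set $\Omega\subset R^d$ and every $\lambda>0$,
$$
\left|N_\Omega(\lambda)-L_d|\Omega|\lambda^{d/2}\right|\leq C_d\lambda^{d/2}\left|\{x\in R^d:~\dist(x,\partial\Omega)<\lambda^{-1/2}\}\right|.
$$
\end{theorem}

In particular, the remainder is $O(\lambda^{(d-1)/2})$ whenever $\partial\Omega$ has finite upper $(d-1)$-dimensional Minkowski content. This covers all Lipschitz domains, and the example of a cube shows that the order is exact. The second result identifies the coefficient approximately.

\begin{theorem}\label{ttwo}
There exist $d_0$ and numbers $\delta_d\to0$ such that, for every bounded Lipschitz domain $\Omega\subset R^d$, $d\geq d_0$,
$$
\limsup_{\lambda\to\infty}\left|\frac{L_d|\Omega|\lambda^{d/2}-N_\Omega(\lambda)}{\frac14L_{d-1}|\partial\Omega|\lambda^{(d-1)/2}}-1\right|\leq\delta_d.
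$$
\end{theorem}

Hence, in large dimensions, every Lipschitz domain satisfies (\ref{polya}) for all large $\lambda$.

Several of our tools have a history. The commutator sum rules are of the kind developed by Harrell and Stubbe \cite{HS}, \cite{St}. The use of a dissipative term and a differential inequality for the resolvent goes back to Mourre \cite{Mo}. Counting eigenvalues by means of a dissipative perturbation and a determinant is familiar from non-self-adjoint problems, see \cite{Sj}. The new step is Proposition \ref{plp}, which makes the errors from all energy scales summable.

\section{Commutator estimates}

In sections 2--4, conditions (a), (b) hold and $\mu\geq\max(1,d/2)$. The constants $C$, and those implied by $O(\cdot)$, depend only on $\kappa$.

We write $\|\cdot\|$, $\|\cdot\|_2$, $\|\cdot\|_1$ for the operator, Hilbert-Schmidt and trace norms. For $d$-tuples of operators, put $Y\cdot Y'=\sum Y_jY_j'$ and
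$$
\|Y\|^2=\max\Big(\Big\|\sum Y_j^*Y_j\Big\|,\Big\|\sum Y_jY_j^*\Big\|\Big),\qquad\|Y\|_2^2=\sum\|Y_j\|_2^2.
$$
Then $\|Y\cdot Y'\|_1\leq\|Y\|_2\|Y'\|_2$. The usual inequalities for the norms of a product remain valid when one factor is a tuple. No factor depending on $d$ appears in them.

Let $p=-i\nabla$ and $\partial_jY=-i[x_j,Y]$. The operations $\partial_j$ obey the Leibniz rule, commute with taking adjoints and vanish on functions of $x$. We have
$$
\partial_jp_k=\delta_{jk},\qquad\partial H=2p,\qquad[p,H]=-i\nabla U.
$$
The operator $H$ has an orthonormal basis of exponentially decaying eigenfunctions $u_k$ with eigenvalues $\lambda_k$. The functions $x_ju_k$ and $p_ju_k$ belong to its domain. This justifies the computations with commutators below, including the identity
\begin{equation}\label{zero}
\Tr\partial_jY=0,
\end{equation}
which will be applied only to finite rank operators with exponentially decaying kernels. In the basis $u_k$,
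\begin{equation}\label{mat}
(\partial f(H))_{kl}=2p_{kl}f[\lambda_k,\lambda_l],\qquad|\lambda_k-\lambda_l||p_{kl}|=|(\nabla U)_{kl}|,
\end{equation}
where $f[\cdot,\cdot]$ is the divided difference.

Fix $\psi\in C_0^\infty(-2,2)$ and $\ph\in C_0^\infty(-3,3)$ with values in $[0,1]$ such that $\psi=1$ on $[-1,1]$ and $\ph=1$ on $[-2,2]$. We abbreviate $\psi(H),\ph(H),\ph'(H)$, etc., to $\psi,\ph,\ph'$. Let $\Pi$ be the spectral projection of $H$ for $[-3,3]$, and let
$$
M=\Tr(w+U)\Pi,\qquad X=\psi\sqrt w.
$$
The number $M$ measures how many states with energy near zero are located at the boundary. Note that $U=U\sqrt w$ and $\nabla U=\nabla U\sqrt w$ almost everywhere. Therefore
$$
\|X\|_2^2\leq\|\sqrt w\,\Pi\|_2^2\leq M,\qquad\|\nabla U\,\Pi\|_2^2\leq\kappa^2M.
$$
Since $p^2\leq H+\mu$, we also have
\begin{equation}\label{pY}
\|pY\|_2\leq2\sqrt\mu\,\|Y\|_2\qquad\text{if}~~Y=\Pi Y.
\end{equation}

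\begin{lemma}\label{lcom}
The following estimates hold:
\begin{gather}
\|U\Pi\|_2^2+\|\sqrt w\,p\Pi\|_2^2\leq C\mu M,\label{c1}\\
\|\partial X\|_2^2\leq C\mu M,\label{c2}\\
\|\Pi(p\cdot\partial\ph-2p^2\ph')\Pi\|_1\leq C\sqrt\mu\,M.\label{c3}
\end{gather}
If the norm of a function $m$ in the Sobolev space $H^2(R)$ is at most $C$, then
\begin{equation}\label{c4}
\|[p,m(H)]\|\leq C,\qquad\|[p,m(H)]\Pi\|_2+\|\Pi[p,m(H)]\|_2\leq C\sqrt M.
\end{equation}
\end{lemma}

\textbf{Proof.} Let $\omega=w+U$, so that $|\nabla\omega|\leq(\kappa+1)\omega$. We multiply the equation for $u_k$, $|\lambda_k|\leq3$, by $\omega\bar u_k$ and integrate. This gives
$$
\int\omega(|\nabla u_k|^2+U|u_k|^2)dx\leq(\mu+3)\int\omega|u_k|^2dx+(\kappa+1)\int\omega|u_k||\nabla u_k|dx.
$$
The Cauchy inequality and summation in $k$ lead to (\ref{c1}).

By (\ref{mat}), the matrix elements of $\partial\psi-2p\psi'$ do not exceed $C|(\nabla U)_{kl}|$. They vanish unless $\lambda_k$ or $\lambda_l$ belongs to $[-3,3]$. Thus $\|\partial\psi-2p\psi'\|_2^2\leq CM$. Since $\partial X=(\partial\psi)\sqrt w$, estimate (\ref{c2}) follows from (\ref{pY}) with $Y=\psi'\sqrt w$.

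The Duhamel formula gives
\begin{align*}
[p,e^{itH}]&=\int_0^te^{i\tau H}\nabla Ue^{i(t-\tau)H}d\tau,\\
\partial e^{itH}-2itpe^{itH}&=-2i\int_0^t(t-\tau)e^{i\tau H}\nabla Ue^{i(t-\tau)H}d\tau.
\end{align*}
The first identity implies (\ref{c4}), because $\int|t\widehat m(t)|dt\leq C$. Together with (\ref{c1}), it also shows that
$$
\|\Pi p\cdot e^{i\tau H}\nabla U\,\Pi\|_1\leq\|\sqrt w\,e^{-i\tau H}p\Pi\|_2\|\nabla U\,\Pi\|_2\leq C(\sqrt\mu+|\tau|)M.
$$
We obtain (\ref{c3}) by integrating the second identity against $\widehat\ph(t)$.
\qed

\section{Annihilation near the boundary}

Let $\ep=K/\sqrt\mu$. The constant $K\geq1$ will be chosen in Proposition \ref{plp}, and until then the constants $C$ do not depend on it. We assume that $\mu\geq K^2$, so that $\mu^{-1/2}\leq\ep\leq1$. Introduce the dissipative operator and its resolvent
$$
A=H-i\ep XX^*,\qquad R=(A-z)^{-1},\qquad z=is,\quad0<s\leq1.
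$$
Both commute with $\ph$ and $\Pi$, and $\|R\|\leq1/s$. Put
$$
T=X^*RX,\quad T'=\frac{dT}{dz}=X^*R^2X,\quad T''=2X^*R^3X,\quad Q=X^*RpRX.
$$
From $\im R=R^*(s+\ep XX^*)R=R(s+\ep XX^*)R^*$ it follows that
\begin{equation}\label{diss}
\im T=s(RX)^*RX+\ep T^*T=sX^*R(X^*R)^*+\ep TT^*.
\end{equation}
In particular, $\|T\|\leq1/\ep$. Since $X$ has finite rank, the number
$$
a=M+\sup_{0<s\leq1}|\Tr T(is)|
$$
is finite. Now (\ref{diss}) implies
\begin{equation}\label{b1}
\|RX\|^2,~\|X^*R\|^2\leq\frac1{\ep s},\qquad\|RX\|_2^2,~\|X^*R\|_2^2\leq\frac as,\qquad\|T\|_2^2\leq\frac a\ep,
\end{equation}
and consequently
\begin{equation}\label{b2}
\|T'\|_1\leq\frac as,\qquad\|T''\|_1\leq\frac{2a}{s^2},\qquad\|T'\|_2^2\leq\frac{a}{\ep s^2}.
\end{equation}
We will need to bound $\int_0^1s\|T'\|_2^2ds$. The last estimate gives only a logarithmically divergent majorant, and the purpose of this section is to remove this divergence.

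The first lemma expresses the fact that the momentum changes only where the annihilation acts.

\begin{lemma}\label{lrep}
There exist $d$-tuples $f_1,\dots,f_4$, depending on $s$, such that $\|f_i\|\leq C$, $\|f_4\Pi\|_2\leq C\sqrt M$ and
\begin{equation}\label{rep}
-[p,R]=RXf_1X^*R+RXf_2+f_3X^*R+f_4.
\end{equation}
Moreover, if $Y$ is one of $\sqrt w$, $[p,\psi]$, $[p,\ph]$, then
\begin{equation}\label{dom}
\|YR\Pi\|_2+\|\Pi RY\|_2\leq C\sqrt{a/s}.
\end{equation}
\end{lemma}

\textbf{Proof.} Let us show that each of these $Y$ admits representations
\begin{equation}\label{lr}
YR=Y_1X^*R+Y_2,\qquad RY=RXY_3+Y_4,
\end{equation}
where $\|Y_i\|\leq C$ and $\|Y_2\Pi\|_2+\|\Pi Y_4\|_2\leq C\sqrt M$. Put $m(\lambda)=(1-\psi(\lambda))/(\lambda-z)$. This function is bounded in $H^2(R)$ uniformly in $s$. We have
$$
1=\psi+m(H)(H-z),\qquad(H-z)R=1+i\ep XX^*R.
$$
Hence
\begin{align*}
\sqrt w\,R&=X^*R+\sqrt w\,m(H)(1+i\ep XX^*R),\\
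[p,\psi]R&=-[p,m(H)](1+i\ep XX^*R)+im(H)\nabla U\sqrt w\,R.
\end{align*}
The first line is the required representation of $\sqrt w\,R$. We substitute it into the second line and use (\ref{c4}) to get the representation of $[p,\psi]R$. For $[p,\ph]R$, one replaces $\psi$ by $\ph$ in the second line and in the function $m$ appearing there. The formulas for $RY$ are obtained by reversing the order of all factors. This proves (\ref{lr}), and (\ref{dom}) follows from (\ref{lr}) and (\ref{b1}).

Further, $-[p,R]=R[p,A]R$, where
$$
[p,A]=-i\sqrt w\,\nabla U\sqrt w-i\ep[p,\psi]\sqrt w\,X^*-i\ep X\sqrt w\,[p,\psi]-\ep X\frac{\nabla w}{w}X^*.
$$
Each term is a product of three factors. The middle one is bounded. The left one is $X$ or one of the operators $Y$, and the right one is $X^*$ or one of the operators $Y$. Thus (\ref{lr}) implies (\ref{rep}).
\qed

Denote
$$
D(s)=\|T'\|_2^2+\mu^{-1}\|Q\|_2^2.
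$$
The next lemma shows that $T''$ is, up to controlled errors, a sum of commutators with the coordinates.

\begin{lemma}\label{lkey}
The following estimates hold:
\begin{gather}
\|\partial T+2Q\|_2^2\leq\frac{C\mu a}{\ep s},\label{k1}\\
\Big\|2\mu T''+\sum_j\partial_jQ_j\Big\|_1\leq C\mu as^{-3/2}+C\sqrt\mu\,D(s).\label{k2}
\end{gather}
\end{lemma}

\textbf{Proof.} We have
\begin{equation}\label{dR}
\partial R=-2RpR+i\ep R\big((\partial X)X^*+X\partial X^*\big)R.
\end{equation}
Therefore
$$
\partial T+2Q=(1+i\ep T)(\partial X^*)RX+X^*R(\partial X)(1+i\ep T),
$$
and (\ref{k1}) follows from (\ref{c2}), (\ref{b1}). In the same way, $\partial(RX)=-2RpRX+E$, where
$$
E=R(\partial X)(1+i\ep T)+i\ep RX(\partial X^*)RX,\qquad\|E\|_2\leq\frac{C\sqrt{\mu M}}{s}.
$$
Also $\partial(X^*R)=-2X^*RpR+\widetilde E$ with the same bound for $\widetilde E$. The Leibniz rule gives
\begin{equation}\label{divQ}
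\sum_j\partial_jQ_j=d\,T'-4\sum_jX^*Rp_jRp_jRX+X^*Rp\cdot E+\widetilde E\cdot pRX.
\end{equation}
By (\ref{pY}) and (\ref{b1}),
\begin{equation}\label{pRX}
\|X^*Rp\|_2+\|pRX\|_2\leq C\sqrt{\mu a/s}.
\end{equation}
Since $d\leq2\mu$, the first, third and fourth terms on the right in (\ref{divQ}) have trace norms $O(\mu as^{-3/2})$. For the second term we write
\begin{equation}\label{split}
\sum_jX^*Rp_jRp_jRX=X^*Rp^2R^2X-X^*Rp\cdot[p,R]RX.
\end{equation}
Due to (\ref{rep}),
$$
-X^*Rp\cdot[p,R]RX=Q\cdot(f_1T'+f_2RX)+X^*Rp\cdot(f_3T'+f_4RX).
$$
The trace norm of this operator does not exceed
$$
C\big(\|Q\|_2+\sqrt{\mu a/s}\big)\big(\|T'\|_2+\sqrt{a/s}\big)\leq C\sqrt\mu\,(D+a/s).
$$
Finally, $p^2=\mu+z+(A-z)+i\ep XX^*-U$, and so
$$
X^*Rp^2R^2X-\frac\mu2T''=\frac z2T''+(1+i\ep T)T'-X^*RUR^2X.
$$
The first two terms on the right have trace norms $O(a/s)$ by (\ref{b2}). By (\ref{c1}), (\ref{b1}) and (\ref{dom}), the trace norm of the last one is at most
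$$
\|X^*R\|\,\|\Pi U\|_2\,\|\sqrt w\,R\Pi\|_2\,\|RX\|\leq C\ep^{-1}\sqrt\mu\,as^{-3/2}\leq C\mu as^{-3/2}.
$$
We substitute these estimates into (\ref{split}), (\ref{divQ}) and arrive at (\ref{k2}).
\qed

\begin{proposition}\label{plp}
If $K=K(\kappa)$ is large enough, then
$$
a\leq CM,\qquad\int_0^1s\|T'(is)\|_2^2ds\leq CM/\ep.
$$
\end{proposition}

\textbf{Proof.} From (\ref{zero}) and (\ref{k1}) it follows that
$$
-\re\sum_j\Tr T^*\partial_jQ_j=\re\sum_j\Tr(\partial_jT)^*Q_j\leq-\|Q\|_2^2+\frac{C\mu a}{\ep s}.
$$
Since $\|T\|\leq1/\ep$, this and (\ref{k2}) give
$$
2\re\Tr T^*T''\leq-\mu^{-1}\|Q\|_2^2+\frac{Ca}{\ep}s^{-3/2}+\frac CKD.
$$
Consider the function $y(s)=\|T(is)\|_2^2$. If $K$ is large, then
$$
\frac{d^2y}{ds^2}=2\|T'\|_2^2-2\re\Tr T^*T''\geq\frac12D-\frac{Ca}{\ep}s^{-3/2}.
$$
We multiply this inequality by $s$ and integrate over $(\delta,1)$. The left-hand side has the primitive $s\frac{dy}{ds}-y$, which is bounded by $3a/\ep$ due to (\ref{b1}), (\ref{b2}). Letting $\delta\to0$, we obtain
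\begin{equation}\label{lp}
\int_0^1sD(s)ds\leq Ca/\ep.
\end{equation}

It remains to estimate $a$. By (\ref{zero}) and (\ref{k2}),
$$
|\Tr T''|\leq Cas^{-3/2}+C\mu^{-1/2}D.
$$
At a point $z=is_1$ we have the trivial bounds $|\Tr T|\leq M/s_1$ and $|\Tr T'|\leq M/s_1^2$. Hence, for $0<s\leq s_1\leq1$, the Taylor formula centered at $s_1$ and (\ref{lp}) imply
$$
|\Tr T(is)|\leq\frac{2M}{s_1}+\int_0^{s_1}t\,|\Tr T''(it)|dt\leq\frac{2M}{s_1}+C\Big(\sqrt{s_1}+\frac1K\Big)a.
$$
The resulting bound is obvious for $s\geq s_1$. We fix $s_1$ and $K$ so that the coefficient of $a$ is at most $1/2$. Since $a<\infty$, it follows that $a\leq CM$.
\qed

From now on $K$ is fixed, and $\mu\geq\mu_0:=K^2$.

\section{Smoothing of the counting function}

Let $n(\lambda)=(1+\lambda/\mu)_+^{d/2}$. Up to a constant factor, this is the integrated density of states of $-\Delta-\mu$. Integration by parts gives
\begin{equation}\label{free}
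\int\Big(\frac d2f+(\lambda+\mu)f'\Big)dn=0,\qquad f\in C_0^1(R).
\end{equation}
Fix an arbitrary number $v$, and put
$$
\nu(f)=\Tr f(H)-v\int f\,dn.
$$
Let $M_1$ be the supremum of $|\nu(f)|$ over functions supported in $[-3,3]$ with $\|f\|_{C^3}\leq1$. The indicator of the negative semi-axis will be approximated by the smooth functions
$$
g_s(\lambda)=(1-\ph^2(\lambda))I_{\lambda<0}+\ph^2(\lambda)\Big(\frac12-\frac1\pi\arctan\frac\lambda s\Big).
$$

\begin{theorem}\label{tsm}
For each $\eta\in(0,1]$,
$$
|N_0-v-\nu(g_\eta)|\leq C\big(\sqrt\eta+\mu^{-1/2}\big)M+C\eta M_1.
$$
\end{theorem}

We need two lemmas. The first one estimates the error caused by the annihilation. Denote $G=(H-z)^{-1}$.

\begin{lemma}\label{ldet}
For $0<\delta<\eta\leq1$,
$$
\Big|\re\int_\delta^\eta\Tr(R-G)ds\Big|+\dim\ker H\leq C\ep M.
$$
\end{lemma}

\textbf{Proof.} The determinant $\det(1+i\ep T)$ equals $\det(H-z)/\det(A-z)$, where both operators are restricted to the range of $\Pi$. Thus it does not vanish, and its logarithmic derivative in $z$ is $\Tr(R-G)$. Since $dz=i\,ds$, the real part of the integral in the lemma is the increment of the argument of this determinant.

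By (\ref{diss}), the eigenvalues $\zeta_k$ of $i\ep T$ satisfy $|\zeta_k|^2\leq-\re\zeta_k$. Since $\zeta_k\neq-1$, we have $\re(1+\zeta_k)>0$. Therefore the sum of the principal values $\sum\arg(1+\zeta_k)$ is a continuous branch of the argument. Moreover, $|\arg(1+\zeta_k)-\im\zeta_k|\leq C|\zeta_k|^2$. The Schur inequality $\sum|\zeta_k|^2\leq\ep^2\|T\|_2^2$ now gives
$$
\Big|\sum\arg(1+\zeta_k)\Big|\leq\ep|\Tr T|+C\ep^2\|T\|_2^2\leq C\ep a\leq C\ep M.
$$

If $Hu=0$, then $(1+i\ep T)X^*u=-isX^*Ru$. The right-hand side tends to zero as $s\to0$ by (\ref{b1}). Hence $-i\ep T$ tends to the identity on the space $X^*\ker H=\sqrt w\,\ker H$, which has the same dimension as $\ker H$. This dimension is therefore at most $\sup_s\ep^2\|T\|_2^2\leq C\ep M$.
\qed

The second lemma shows that the density of states of $A$ is close to the free one. Put
$$
\ell(z)=\Tr\ph^2R-v\int\frac{\ph^2(\lambda)}{\lambda-z}dn.
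$$

\begin{lemma}\label{lell}
For each $\eta\in(0,1]$,
$$
\int_0^\eta|\ell(is)|ds\leq C\big(\sqrt\eta+\mu^{-1/2}\big)M+C\eta M_1.
$$
\end{lemma}

\textbf{Proof.} Let $B=\ph R$, so that $B=\Pi B\Pi$ and $\|B\|\leq1/s$. We apply (\ref{zero}) to $p_j\ph R\ph$, use (\ref{dR}) and sum over $j$:
\begin{equation}\label{tr1}
2\sum_j\Tr p_jBp_jB=d\Tr\ph^2R+\Tr(p\cdot\partial\ph+\partial\ph\cdot p)B+i\ep\Tr\,p\cdot B\,\partial(XX^*)B.
\end{equation}
The last term is $O(\mu Ms^{-3/2})$ by (\ref{c2}) and (\ref{pRX}). Note that $\ph'B=B\ph'=\ph\ph'G$. Hence, by (\ref{c3}) and its adjoint, the middle term on the right equals
$$
2\Tr p^2(\ph^2)'G+O(\sqrt\mu\,M/s).
$$
The left-hand side of (\ref{tr1}) equals $2\Tr p^2B^2+\sum_j\Tr[p_j,B]^2$. In order to estimate the last sum, we write
$$
[p,B]=\ph[p,R]\Pi+[p,\ph]R\Pi+\Pi R[p,\ph](1-\Pi).
$$
Lemma \ref{lrep} and (\ref{b1}) show that
$$
\|[p,B]+RXf_1X^*R\|_2\leq C\sqrt{M/s},\qquad\|RXf_1X^*R\|_2\leq Cs^{-1}\sqrt{M/\ep}.
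$$
Since $\Tr(RXf_{1,j}X^*R)^2=\Tr(f_{1,j}T')^2$, we get
$$
\Big|\sum_j\Tr[p_j,B]^2\Big|\leq C\|T'\|_2^2+C\ep^{-1/2}Ms^{-3/2}.
$$

Next we replace $p^2=H+\mu-U$ by $H+\mu$. By (\ref{c1}) and (\ref{dom}), the errors are
\begin{gather*}
|\Tr UB^2|\leq\|B\|\,\|\Pi U\|_2\|\sqrt w\,B\|_2\leq C\sqrt\mu\,Ms^{-3/2},\\
|\Tr U(\ph^2)'G|\leq C\|\Pi U\|_2\|\sqrt w\,\Pi\|_2\leq C\sqrt\mu\,M.
\end{gather*}
Besides,
$$
\Tr(H+\mu)B^2=(\mu+z)\Tr\ph^2R^2+\Tr\ph^2R+i\ep\Tr T',
$$
and the last term is $O(M/s)$. Thus (\ref{tr1}) takes the form
$$
(\mu+z)\Tr\ph^2R^2=\Big(\frac d2-1\Big)\Tr\ph^2R+\Tr q(H)+O\big(\mu Ms^{-3/2}+\|T'\|_2^2\big),
$$
where $q(\lambda)=(\lambda+\mu)(\ph^2)'(\lambda)/(\lambda-z)$ and $\|q\|_{C^3}\leq C\mu$.

Identity (\ref{free}) with $f=\ph^2/(\lambda-z)$ is the same relation for the measure $dn$, without the error term. We multiply it by $v$, subtract, and divide by $\mu+z$. This gives
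$$
|\ell'(is)|\leq|\ell(is)|+C\big(M_1+Ms^{-3/2}+\mu^{-1}\|T'\|_2^2\big).
$$
Since $R-G=i\ep GXX^*R$, we also have $|\ell(i)|\leq CM_1+M$. By the Gronwall inequality,
$$
|\ell(is)|\leq C\Big(M_1+Ms^{-1/2}+\mu^{-1}\int_s^1\|T'(it)\|_2^2dt\Big).
$$
We integrate in $s$ and apply Proposition \ref{plp} to the last term.
\qed

\textbf{Proof of Theorem \ref{tsm}.} We have $\frac{\partial}{\partial s}g_s=\frac1\pi\re\frac{\ph^2}{\lambda-is}$ and $\ph^2(R-G)=R-G$. Therefore
$$
\nu(g_\eta)-\nu(g_\delta)=\frac1\pi\re\int_\delta^\eta\big(\ell(is)-\Tr(R-G)\big)ds.
$$
As $\delta\to0$, the number $\nu(g_\delta)$ tends to $N_0-\frac12\dim\ker H-v$. The theorem now follows from Lemmas \ref{ldet} and \ref{lell}.
\qed

\section{Comparison with the heat kernel}

This section completes the proof of Theorem \ref{tgen}. Denote $\rho=L_d\mu^{d/2}$.

\begin{lemma}\label{lheat}
Let $V$ be a Lipschitz function with $\liminf_{|x|\to\infty}V(x)/|x|>0$, and let $H_V=-\Delta-\mu+V$. Let $g\in C^3(R)$ vanish for $\lambda\geq5$ and satisfy $|g^{(j)}(\lambda)|\leq e^{-\lambda/2}$, $0\leq j\leq3$. Then
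$$
\Big|\Tr g(H_V)-\rho Z(V)\int g\,dn\Big|\leq\alpha\rho\int(|V|+|\nabla V|^2)\pi_V\,dx,
$$
where $\alpha$ depends only on $d$ and $\mu$. If $\mu=d/2\geq1$, one can take $\alpha=C\mu^{-1/2}$ with an absolute constant $C$.
\end{lemma}

\textbf{Proof.} Put $J=\int e^{-\lambda}dn=e^\mu\mu^{-d/2}\Gamma(d/2+1)$. The kernel of $e^{-H_V}$ on the diagonal equals $\rho J\pi_V(x)$. Let
$$
\widetilde g(\lambda)=g(\lambda)-ce^{-\lambda},\qquad c=J^{-1}\int g\,dn.
$$
We need to estimate $\Tr\widetilde g(H_V)$. The function
$$
f(\lambda)=\int_0^1t^{d/2-1}\,\widetilde g(t\lambda-(1-t)\mu)dt
$$
solves the equation $\frac d2f+(\lambda+\mu)f'=\widetilde g$. Since $\int\widetilde g\,dn=0$, the same integral over $(0,\infty)$ vanishes when $\lambda>-\mu$. Hence
$$
f(\lambda)=c\int_1^\infty t^{d/2-1}e^{(1-t)\mu-t\lambda}dt,\qquad\lambda\geq5.
$$
We use the first formula for $\lambda\leq5$ and the second one for $\lambda\geq5$. They give $|f^{(j)}(\lambda)|\leq C\alpha_1e^{-\lambda}$ for $j\leq3$, where
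$$
\alpha_1=\int_0^1t^{d/2-1}e^{(1-t)\mu/2}dt+|c|\int_0^\infty t^{d/2-1}(1+t^3)e^{(1-t)\mu}dt.
$$

Formulas (\ref{zero}), (\ref{mat}) are valid for $H_V$ as well. When applied to $p_jf(H_V)$, they lead to the sum rule
$$
\Tr\Big(\frac d2f(H_V)+p^2f'(H_V)\Big)=\sum_{k,l}|p_{kl}|^2\Big(\frac{f'(\lambda_k)+f'(\lambda_l)}2-f[\lambda_k,\lambda_l]\Big).
$$
The last bracket is the error of the trapezoidal rule for $f'$. It is bounded by $C\alpha_1(\lambda_k-\lambda_l)^2(e^{-\lambda_k}+e^{-\lambda_l})$. Hence the right-hand side does not exceed $C\alpha_1\Tr|\nabla V|^2e^{-H_V}$. (The sum rule is first derived for $f$ cut off at large $\lambda$, and this bound allows one to remove the cutoff.) Since $p^2=H_V+\mu-V$, we obtain
$$
|\Tr\widetilde g(H_V)|\leq C\alpha_1\Tr(|V|+|\nabla V|^2)e^{-H_V}.
$$
This is the required estimate with $\alpha$ equal to a bound for $C\alpha_1J$.

Now let $\mu=d/2$. Then $J\asymp\sqrt\mu$ by the Stirling formula, and $dn\leq e^{\lambda+1}d\lambda$. Thus $|c|\leq C\mu^{-1/2}$. The first integral in $\alpha_1$ is at most $2/\mu$, because $te^{1-t}\leq1$. The second one is $O(\mu^{-1/2})$, again by the Stirling formula. Hence $\alpha_1J\leq C\mu^{-1/2}$.
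\qed

\textbf{Proof of Theorem \ref{tgen}.} Consider the potentials
$$
V_0=U\geq V_1=U/2-w\geq V_2=U/4-2w.
$$
The differences $V_0-V_1$ and $V_1-V_2$ are at least $(U+w)/4$. For a convex function $g$, the Peierls inequality gives
\begin{equation}\label{peierls}
-\Tr(V_j-V_{j+1})g'(H_{V_j})\leq\Tr g(H_{V_{j+1}})-\Tr g(H_{V_j}),\qquad j=0,1.
\end{equation}
With $g=e^{-\lambda}$, this implies $\int(U+w)\pi_{V_j}dx\leq4P$. Since $|V_j|+|\nabla V_j|^2\leq C(U+w)$, the right-hand side in Lemma \ref{lheat} is at most $C\alpha\rho P$ for $V=V_0$ and $V=V_1$.

Next we use (\ref{peierls}) with $j=0$ and $g=(5-\lambda)_+^4$. Its left-hand side is at least $M$. We apply Lemma \ref{lheat} to both terms on the right and get
$$
M\leq C\rho P\Big(\alpha+\int(5-\lambda)_+^4dn\Big).
$$
Choose $v=\rho Z(U)$ in section 4. The same lemma gives
$$
M_1\leq C\alpha\rho P,\qquad|\nu(g_\eta)|\leq C\alpha\eta^{-3}\rho P.
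$$
Theorem \ref{tsm} with $\eta=1$ now proves the last statement of Theorem \ref{tgen}. If $\mu=d/2$, then $M\leq C\rho P$, and Theorem \ref{tsm} implies
$$
|N_0-\rho Z(U)|\leq C\big(\sqrt\eta+\mu^{-1/2}\eta^{-3}\big)\rho P.
$$
The choice $\eta=\mu^{-1/7}$ leads to (\ref{gen}).
\qed

\section{Convex domains}

In the last two sections we use the signed distance
$$
r(x)=\dist(x,R^d\setminus\Omega)-\dist(x,\Omega),
$$
and apply Theorem \ref{tgen} to
\begin{equation}\label{Uw}
U=\kappa(\delta-r)_+,\qquad w=e^{-(r-\delta)_+},\qquad0\leq\delta\leq1.
\end{equation}
Conditions (a), (b) hold for any bounded open set $\Omega$. If $\delta=0$, then $U=0$ in $\Omega$, and the variational principle gives $N_\Omega(\mu)\leq N_0$.

Let $\beta_t$ be one coordinate of the bridge $b_t$. For a half-space and $\delta=0$, we have $\pi_U=\sigma_\kappa(r)$, where
$$
\sigma_\kappa(\tau)=E\exp\Big(-\kappa\int_0^1(\beta_t-\tau)_+dt\Big).
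$$
This function increases from $0$ to $1$, and $\sigma_\kappa(\tau)\leq Ce^{8\tau}$ for $\kappa\geq8$ with an absolute constant $C$. The probability that $\max\beta_t\geq\tau>0$ equals $e^{-\tau^2}$. Therefore $\sigma_\kappa(\tau)$ decreases to $(1-e^{-\tau^2})I_{\tau>0}$ as $\kappa\to\infty$. By dominated convergence, for $0\leq h\leq7$,
\begin{equation}\label{gam}
\gamma_\kappa(h):=\int_Re^{-h\tau}\big(I_{\tau>0}-\sigma_\kappa(\tau)\big)d\tau\to\int_0^\infty e^{-h\tau-\tau^2}d\tau,\quad\kappa\to\infty.
\end{equation}
The function $\gamma_\kappa(h)$ decreases in $h$, since the bracket has the sign of $\tau$.

\textbf{Proof of Theorem \ref{tpolya}.} After a dilation of $\Omega$ we may assume that $\lambda=\mu=d/2$. Put $S=|\partial\Omega|$ and $h=S/|\Omega|$. We have to show that
$$
N_\Omega(\mu)\leq\rho\big(|\Omega|-\min\{|\Omega|/2,~S/10\}\big).
$$

The function $r$ is the minimum of the signed distances to the supporting hyperplanes of $\Omega$. Thus it is concave, and for each $x$ there is a unit vector $e$ such that
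\begin{equation}\label{supp}
r(x+y)\leq r(x)-e\cdot y,\qquad y\in R^d.
\end{equation}
By the Brunn-Minkowski inequality, $\ln|\{r>\tau\}|$ is a concave function of $\tau$. Its left derivative at zero is $-h$. Hence
\begin{equation}\label{BM}
|\{r>\tau\}|\leq|\Omega|e^{-h\tau},\qquad\tau\in R.
\end{equation}

\textit{The case $h\leq7$.} The limit in (\ref{gam}) for $h=7$ is at least $\frac17-\frac2{343}>\frac18$. We fix an absolute constant $\kappa\geq32$ such that $\gamma_\kappa(7)\geq1/8$, and take $\delta=0$ in (\ref{Uw}). From (\ref{supp}) it follows that $\pi_U(x)\leq\sigma_\kappa(r(x))$. Together with (\ref{BM}), this gives
\begin{equation}\label{gain}
Z(U)\leq|\Omega|\int_Re^{-h\tau}d\sigma_\kappa(\tau)=|\Omega|-S\gamma_\kappa(h)\leq|\Omega|-S/8.
\end{equation}

Let us estimate $P$. The convex sets $\{r>\tau\}\subset\Omega$, $\tau>0$, have surface area at most $S$. The coarea formula inside $\Omega$ and (\ref{BM}) outside $\Omega$ imply
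$$
\int_\Omega e^{-r}dx\leq S,\qquad\int_{R^d\setminus\Omega}e^{8r}dx\leq\frac{|\Omega|h}{8-h}\leq S.
$$
By the Jensen inequality in (\ref{Z}),
$$
Z(U/4-2w)\leq\int e^{2w-U/4}dx\leq|\Omega|+2e^2S.
$$
If $y\notin\Omega$, the probability that $y-b_t\in\Omega$ is at most $e^{-r^2(y)}$ by (\ref{supp}). Therefore
$$
Z(U)\geq\int_\Omega\Big(1-E\int_0^1U(x+b_t)dt\Big)dx\geq|\Omega|-\int U(y)e^{-r^2(y)}dy\geq|\Omega|-CS.
$$
Thus $P\leq CS$ with an absolute constant $C$. Now (\ref{gen}) and (\ref{gain}) give, for large $d$,
$$
N_\Omega(\mu)\leq N_0\leq\rho\big(|\Omega|-S/8+Cd^{-1/14}S\big)\leq\rho\big(|\Omega|-S/10\big).
$$

\textit{The case $h>7$.} Here Theorem \ref{tgen} is not needed. Let $\lambda_j$ be the Dirichlet eigenvalues, and let $F(t)=\sum(t-\lambda_j)_+^2$. The Yang inequality \cite{HS}, \cite{HH}
$$
\sum(t-\lambda_j)_+^2\leq\frac4d\sum\lambda_j(t-\lambda_j)_+,\qquad t>0,
$$
means that $F(t)/t^{\mu+2}$ is non-decreasing. The median of the Gamma distribution with the parameter $\mu+3$ exceeds $\mu+1$. Hence
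$$
\sum e^{-\lambda_j}=\frac12\int_0^\infty F(t)e^{-t}dt\geq\frac{F(\mu+1)\,\Gamma(\mu+3)}{4(\mu+1)^{\mu+2}}.
$$
Since $N_\Omega(\mu)\leq F(\mu+1)$, it follows that
$$
N_\Omega(\mu)\leq4e\rho Z_\Omega,\qquad Z_\Omega=(4\pi)^{d/2}\sum e^{-\lambda_j}.
$$
The number $Z_\Omega$ is the integral over $\Omega$ of the probability that $x+b_t$ stays in $\Omega$. By (\ref{supp}), this probability is at most $1-e^{-r^2(x)}\leq r^2(x)$. Thus (\ref{BM}) gives $Z_\Omega\leq2|\Omega|/h^2$, and
$$
N_\Omega(\mu)\leq\frac{8e}{49}\rho|\Omega|\leq\frac12\rho|\Omega|.
$$
\qed

\section{The remainder in Weyl's law}

We begin with an estimate of $N_\Omega$ from below.

\begin{lemma}\label{lims}
Let $\Omega$ be a bounded open set, and let $U$ be given by (\ref{Uw}) with $\kappa\delta^3\geq4\pi^2$. Then
$$
N_\Omega(\mu)\geq N_0-c\rho\int e^{-\kappa|r-\delta/2|/2}dx,
$$
where $c$ depends only on $d$ and $\mu$. If $\mu=d/2$, one can take $c=2e$.
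\end{lemma}

\textbf{Proof.} Put $\theta=\frac\pi2\min(1,2r_+/\delta)$ and $\widetilde U=\kappa|r-\delta/2|/2$. The condition on $\kappa$ implies $|\nabla\theta|^2\leq U/2$. Besides, $U/2\geq\widetilde U$ on the support of $\cos\theta$. For $u$ in the form domain of $H$, let $u_1=u\sin\theta\in H_0^1(\Omega)$ and $u_2=u\cos\theta$. Since
$$
|\nabla u|^2=|\nabla u_1|^2+|\nabla u_2|^2-|\nabla\theta|^2|u|^2,
$$
we have, in the sense of quadratic forms,
$$
(Hu,u)\geq((-\Delta-\mu)u_1,u_1)+(H_{\widetilde U}u_2,u_2).
$$
The map $u\mapsto(u_1,u_2)$ is injective. Hence $N_0-N_\Omega(\mu)$ does not exceed the number of non-positive eigenvalues of $H_{\widetilde U}$, which is at most $\Tr(1-H_{\widetilde U})_+^2$. We use the sharp Lieb-Thirring inequality \cite{LW}
$$
\Tr(V+\Delta)_+^2\leq(2\pi)^{-d}\iint(V(x)-|\xi|^2)_+^2d\xi dx
$$
with $V=\mu+1-\widetilde U$. Its right-hand side equals
$$
2\rho\iint(1-\widetilde U(x)-\lambda)_+n(\lambda)d\lambda dx.
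$$
It remains to note that $n(\lambda)\leq C(d,\mu)e^\lambda$, and that $n(\lambda)\leq e^\lambda$ if $\mu=d/2$.
\qed

Let $V$ be either $U$ or $U/4-2w$, where $U,w$ are given by (\ref{Uw}) and $\kappa\geq4$. Then $V\geq-2$, $|V|\leq Ce^{-r}$ and $e^{-V}\leq Ce^r$ on $R^d$. We also have $|r(x+b_t)-r(x)|\leq|b_t|$. The first two bounds for $x\in\Omega$, and the third one with the Jensen inequality for $x\notin\Omega$, give
\begin{equation}\label{loc}
|\pi_V(x)-I_\Omega(x)|\leq C(d,\kappa)e^{-|r(x)|}.
\end{equation}

\textbf{Proof of Theorem \ref{tweyl}.} Take $\kappa=40$ and $\mu=\max(\mu_0,d/2)$. After a dilation we may assume that $\lambda=\mu$. By (\ref{loc}), both $|Z(U)-|\Omega||$ and $P$ are at most $C_d\int e^{-|r|}dx$. We apply Theorem \ref{tgen} with $\delta=0$ to estimate $N_\Omega$ from above, and Theorem \ref{tgen} and Lemma \ref{lims} with $\delta=1$ to estimate it from below. The result is
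$$
\big|N_\Omega(\mu)-\rho|\Omega|\big|\leq C_d\int e^{-\dist(x,\partial\Omega)}dx.
$$
Choose a maximal family of disjoint balls of radius $\mu^{-1/2}$ centered on $\partial\Omega$. Every boundary point is within distance $2$ of one of the centers. Thus the integral is at most $C_d$ times the number of the balls. This number does not exceed $C_d|\{\dist(x,\partial\Omega)<\mu^{-1/2}\}|$.
\qed

\textbf{Proof of Theorem \ref{ttwo}.} Let $\mu=d/2$ and $t=\sqrt{\lambda/\mu}$, so that $N_\Omega(\lambda)=N_{t\Omega}(\mu)$. We construct $r,U,w$ for the domain $t\Omega$, put $S=t^{d-1}|\partial\Omega|$, and let $t\to\infty$ with $d,\kappa,\delta$ fixed.

Each of the two potentials in (\ref{loc}) has the form $V=\Phi(r)$. Let us show that
\begin{equation}\label{blow}
\lim_{t\to\infty}\frac{|t\Omega|-Z(V)}{S}=\int_R\Big(I_{\tau>0}-Ee^{-\int_0^1\Phi(\tau-\beta_u)du}\Big)d\tau.
\end{equation}
By (\ref{loc}) and a partition of unity, it is enough to consider a piece of $\Omega$ lying above the graph of a Lipschitz function $\chi(y)$, $y\in R^{d-1}$. We use the coordinates $x=(ty,t\chi(y)+\xi)$, for which $dx=t^{d-1}dyd\xi$. In these coordinates $|r|\geq c|\xi|$ with $c>0$ independent of $t$, so (\ref{loc}) provides an integrable majorant.

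For almost every $y$ the function $\chi$ is differentiable at $y$. Then the signed distance, with the origin placed at $(ty,t\chi(y))$, converges locally uniformly to the signed distance of the tangent half-space. Hence $I_{t\Omega}-\pi_V$ tends to the integrand in (\ref{blow}) at the point $\tau=\xi/\sqrt{1+|\nabla\chi(y)|^2}$. The dominated convergence theorem and the formula for the area of a graph prove (\ref{blow}). The same argument shows that the integral in Lemma \ref{lims} equals $(4/\kappa+o(1))S$.

The right-hand side of (\ref{blow}) does not depend on $d$ or $\Omega$. For $V=U$ it equals $\gamma_\kappa(0)+\delta$. It also follows from (\ref{blow}) that $\lim P/S\leq C(\kappa)$. We now use (\ref{gen}) with $\delta=0$, and then (\ref{gen}) and Lemma \ref{lims} with $\delta=(4\pi^2/\kappa)^{1/3}$, $\kappa\geq40$. For $d\geq2\mu_0(\kappa)$, this gives
$$
\limsup_{t\to\infty}\left|\frac{\rho|t\Omega|-N_{t\Omega}(\mu)}{\rho S}-\gamma_\kappa(0)\right|\leq\Big(\frac{4\pi^2}{\kappa}\Big)^{1/3}+\frac{8e}{\kappa}+C(\kappa)d^{-1/14}.
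$$
By (\ref{gam}), $\gamma_\kappa(0)\to\sqrt\pi/2$ as $\kappa\to\infty$. Finally,
$$
\rho|t\Omega|=L_d|\Omega|\lambda^{d/2},\qquad\rho S=\sqrt\mu\,L_d|\partial\Omega|\lambda^{(d-1)/2},
$$
and $\frac{\sqrt\pi}{2}\sqrt\mu\,L_d\sim\frac14L_{d-1}$ as $d\to\infty$. It remains to let $\kappa=\kappa(d)$ tend to infinity slowly enough.
\qed

\end{document}
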